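\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\def\Z{{\bf Z}}\def\R{{\bf R}}\def\Q{{\bf Q}}\def\CP{{\bf CP}}
\def\Kh{{\rm Kh}}\def\Lee{{\rm Lee}}
\def\cS{{\cal S}}\def\cF{{\cal F}}\def\ss{{\mathfrak s}}
\def\noi{\noindent}\def\cqfd{\hfill$\square$}\def\sk{\vskip 12pt}
\begin{document}
\centerline{\bf Khovanov homology detects exotic closed surfaces}
\vskip 36pt
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noi{\bf Abstract.} The Khovanov functor takes the same value on all embeddings of a closed oriented surface in $\R^4$. We show that it can nevertheless detect exotic closed surfaces in closed $4$-manifolds. For every $g\geq1$, the connected sum of $\CP^2$ and $g$ copies of $S^1\times S^3$ contains infinitely many surfaces of genus $g$ which are topologically isotopic but pairwise inequivalent under diffeomorphisms. Surgery turns them into exotic surface links in $\CP^2$.
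\sk
\noi{\bf Keywords:} Khovanov homology, closed surface, exotic embedding, skein lasagna module, rim surgery.

\noi{\bf Mathematics Subject Classification (2020):} 57K18, 57K45, 57K40
\vskip 24pt
\noi{\bf Introduction.}
\sk
One reason for making Khovanov homology [Kh] functorial was the hope of finding combinatorial invariants of closed surfaces in dimension $4$. Cobordism maps do exist ([Ja], [BN]), but the number they attach to a closed oriented surface in $\R^4$ is independent of the embedding. This was proved by Tanaka [Ta] and Rasmussen [Ra2] for connected surfaces. Vogel [Vo] gave a functor without sign ambiguity and proved the same statement for all closed oriented surfaces and all Frobenius algebras of rank $2$.

For surfaces which are not closed the theory has been more successful. Hayden and Sundberg [HS] used it to detect exotic surfaces with boundary in the $4$-ball, and Teng [Te] to detect exotic planes in $\R^4$. With the skein modules of Morrison, Walker and Wedrich [MWW], Ren and Willis [RW] detected exotic $4$-manifolds with boundary, as well as exotic surfaces with boundary in punctured sums of projective planes. As far as we know, the exotic closed surfaces in closed $4$-manifolds found so far (for instance in [FKV], [FS], [Fi], [Ki]) have all been detected by gauge theory or Floer homology. The purpose of this paper is to detect such surfaces with the Khovanov functor.

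Let $K$ be a knot in $S^3$, $U$ be the unknot and $g\geq1$ be an integer. Consider the following connected sum of pairs:
$$(M_g,F_g(K))=(\CP^2,\CP^1)\ \#\ (S^1\times S^3,S^1\times K)\ \#\ (g-1)(S^1\times S^3,S^1\times U)$$
The closed manifold $M_g$ does not depend on $K$, and $F_g(K)$ is a smooth closed connected oriented surface of genus $g$. Denote by $\Kh$ the rational Khovanov homology.
\sk
\noi{\bf Theorem A:} {\sl 1) If $K$ is slice, an ambient topological isotopy of $M_g$ sends $F_g(K)$ to $F_g(U)$.

2) If a diffeomorphism of $M_g$ sends $F_g(K)$ to $F_g(K')$, or if the exteriors of these surfaces are diffeomorphic, then $\dim\Kh(K)=\dim\Kh(K')$.

Consequently $M_g$ contains infinitely many surfaces of genus $g$ which are topologically isotopic and have pairwise non diffeomorphic exteriors.}
\sk
No gauge theory enters the proof. If one adds the theorem of Kronheimer and Mrowka that $\Kh$ detects the unknot [KM], it follows that $F_g(K)$ is an exotic copy of $F_g(U)$ for {\sl every} nontrivial slice knot $K$. The surface $F_g(K)$ is obtained from $F_g(U)$ by a rim surgery. Such a surgery is classically detected through the Alexander polynomial of $K$ [FS], which plays no role here.

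The ambient manifold can be made simply connected by adding spheres to the surface.
\sk
\noi{\bf Theorem B:} {\sl For every $g\geq1$, there are infinitely many smooth surface links in $\CP^2$, each consisting of a trivial link of $g$ spheres and a surface of genus $g$ homologous to a line, which are topologically isotopic and pairwise inequivalent under diffeomorphisms of $\CP^2$.}
\sk
Both results come from a lower bound on the sections of $F_g(K)$ by $3$-spheres. Let $\gamma_1$ be a circle $S^1\times\{*\}$ in the summand of $M_g$ containing $S^1\times K$.
\sk
\noi{\bf Theorem C:} {\sl Let $K$ be any knot. Let $Y$ be a smooth $3$-sphere in $M_g$, transverse to $F_g(K)$, whose intersection number with $\gamma_1$ is not zero. Then, for a suitable orientation of $Y$, there is an injective homogeneous linear map from $\Kh(K)$ to the Khovanov homology of the link $Y\cap F_g(K)\subset Y$.}
\sk
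Instead of evaluating the functor on the closed surface, we evaluate it on a large piece of the universal cover of $M_g$. There the surface runs along a cylinder $\R\times K$. We show that the identity of $\Kh(K)$ survives all the connected sums and has to factor through the section by $Y$. The summands $(\CP^2,\CP^1)$ kill the meridian, and with it the topological knotting, but they do not kill this identity.

The use of a blow-up for this purpose and the non-vanishing result of section 3 are due to Ren and Willis [RW]. The connected sum formula of section 2 is due to Manolescu and Neithalath [MN]. These authors work with framed $gl_2$ homology. We give proofs for Vogel's functor, where the required signs follow from his theorem on closed surfaces. Factoring an identity map to bound a rank is in the spirit of [LZ]. The new steps are in sections 4 to 6. We do not obtain exotic surfaces in $S^4$.
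\vskip 24pt
\noi{\bf 1. The Khovanov functor.}
\sk
Manifolds, links and surfaces are smooth and oriented unless otherwise stated. Tensor products of graded spaces obey the Koszul sign rule, which will be left implicit.
\sk
\noi{\bf 1.1 The functor $\Psi$.} Consider the Frobenius $\Q[t]$-algebra $R=\Q[t][\alpha]/(\alpha^2-t)$, with counit $1\mapsto0$, $\alpha\mapsto1$. Let $\Psi$ be the functor of [Vo, Remark 5.6] for this algebra. We need the following properties.

(V1) $\Psi$ is a monoidal functor from the category of cobordisms of links in $\R^3$ to the homotopy category of $\Q[t]$-complexes [Vo, Theorem A]. It sends a link to its usual Khovanov complex, and a cobordism to the usual map up to sign. Planar isotopies of diagrams act by the tautological identifications.

(V2) If $S\subset\R^4$ is a closed connected surface, $\Psi(S)$ depends only on the genus of $S$ [Vo, Theorem C].

Setting $t=0$ and taking homology, we get $\Kh(L)=\oplus\,\Kh^{h,q}(L)$. We use the usual conventions: for the unknot, $1$ and $\alpha$ have bidegrees $(0,1)$ and $(0,-1)$, and a cobordism $S$ has bidegree $(0,\chi(S))$. Multiplication by $\alpha$ at a point $p\in L$ is an operator $\alpha_p$ of bidegree $(0,-2)$. Adding a trivial handle near $p$ to a cobordism ending at $L$ composes its map with $\pm2\alpha_p$.
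\sk
\noi{\bf 1.2 Lee homology.} Setting $t=1$, we get the Lee homology $\Lee(L)=\oplus\,\Lee^h(L)$. Let $\cF_j$ be the subspace of classes represented by chains of $q$-degree at least $j$. There is a spectral sequence from $\Kh(L)$ to $\Lee(L)$, natural for cobordisms, whose differentials raise $h$ by $1$. The following facts are in [Le], [Ra1], [Ra2] and [BW]. In them $o_0$ is the given orientation of a nonempty link $L$, and $\overline o$ is the opposite of an orientation $o$.

(L1) $\Lee(L)$ has a basis $(\ss_o)$ indexed by the orientations of $L$. The homological degree of $\ss_o$ is $(w(o_0)-w(o))/2$, where $w$ is the writhe of a diagram. We have $\alpha_p\ss_o=\pm\ss_o$, and this sign changes exactly when the component through $p$ is reversed.

(L2) Let $S$ be a cobordism from $L$ to $L'$ without closed components. The image of $\ss_o$ is a sum of nonzero multiples of generators $\ss_{o'}$, with one term for each orientation of $S$ inducing $o$ on $L$. Here $o'$ is the orientation induced on $L'$. The links $L$ and $L'$ may be empty, with $\ss_\emptyset=1$.

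(L3) If $s$ is the Rasmussen invariant of $L$, then $\ss_{o_0}$ lies in $\cF_{s-1}$ but not in $\cF_{s+1}$, and one of the two classes $\ss_{o_0}\pm\ss_{\overline o_0}$ lies in $\cF_{s+1}$.
\sk
\noi{\bf 1.3 Lemma:} {\sl Let $C$ be the trace of an isotopy from a nonempty oriented link $L$ to itself. Then $C$ fixes $\ss_{o_0}$.}
\sk
\noi{\bf Proof:} By (L2), $C$ multiplies $\ss_{o_0}$ and $\ss_{\overline o_0}$ by scalars $c$ and $\overline c$. Choose connected cobordisms $S$ from $\emptyset$ to $L$ and $S'$ from $L$ to $\emptyset$. Then $S$ sends $1$ to $u\ss_{o_0}+\overline u\ss_{\overline o_0}$, and $S'$ sends these two generators to $v$ and $\overline v$, where $u,\overline u,v,\overline v$ are nonzero. The closed surfaces $S'CS$ and $S'S$ are connected and have the same genus. So (V2) gives:
$$uv\,c+\overline u\,\overline v\,\overline c=uv+\overline u\,\overline v$$
Adding a trivial handle to $S$ changes $(u,\overline u)$ into $\pm2(u,-\overline u)$. Hence we also have $uv\,c-\overline u\,\overline v\,\overline c=uv-\overline u\,\overline v$, and $c=1$.\cqfd
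\sk
\noi{\bf 1.4 Proposition:} {\sl The functor $\Kh$ extends in the following way.

1) A link $L$ in a $3$-sphere $Y$ has a bigraded homology $\Kh(Y,L)$, functorial for orientation preserving diffeomorphisms, with $\Kh(S^3,L)=\Kh(L)$ and $\Kh(Y,\emptyset)=\Q$.

2) Let $B$ be a $4$-ball containing disjoint $4$-balls $B_i$ in its interior. Let $\Sigma$ be a compact surface properly embedded in $B\setminus\cup\,{\rm int}\,B_i$, with boundary links $L\subset\partial B$ and $L_i\subset\partial B_i$. Then $\Sigma$ induces a map of bidegree $(0,\chi(\Sigma))$:
$$\bigotimes_i\Kh(\partial B_i,L_i)\longrightarrow\Kh(\partial B,L)$$
These maps extend the cobordism maps, are invariant under isotopy and are compatible with gluing.

3) If $L$ is the split union of $L_1$ and $L_2$, the map given by two balls and the product surface is an isomorphism.}
\sk
\noi{\bf Proof:} This is the construction of [MWW, sections 4 and 5]. It applies to any monoidal link homology functor on which the full rotation of $\R^3$ and the sweep-around move act trivially; see [We, Theorem 2.1] for the statement in this generality. The framings used there can be ignored: every surface in 2) admits one, and our maps do not depend on it.

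Monoidality and the condition on the rotation follow from (V1). The sweep-around move is the trace of an isotopy from a link to itself. It acts on the complex over $\Q[t]$ as $\pm$Id up to homotopy, by the extension of the theorem of [MWW] given in [LS, section 3]. Lemma 1.3 shows that the sign is $+$.\cqfd
\sk
\noi{\bf 1.5 Lemma:} {\sl For every knot $K$, the operator $\alpha_p$ is not zero on $\Kh(K)$.}
\sk
\noi{\bf Proof:} The operator $\alpha_p$ makes $\Psi(K)$ a finite complex of free graded $\Q[\alpha]$-modules, with $t=\alpha^2$. Such a complex is a direct sum of copies of $\Q[\alpha]$ and of complexes $\alpha^k:\Q[\alpha]\to\Q[\alpha]$. As $\Lee(K)\neq0$, there is a summand of the first kind. So $\Q[\alpha]/(\alpha^2)$ is a summand of $\Kh(K)$.\cqfd
\vskip 24pt
\noi{\bf 2. Skein modules.}
\sk
\noi{\bf 2.1 Definition} ([MWW])\,{\bf:} Let $Z$ be a $4$-manifold without boundary. A {\sl filling} of $Z$ consists of finitely many disjoint $4$-balls $B_i$, called inputs, a compact surface $\Sigma$ properly embedded in $Z\setminus\cup\,{\rm int}\,B_i$, and labels $v_i\in\Kh(\partial B_i,L_i)$, where $L_i=\Sigma\cap\partial B_i$. Its bidegree is $(0,\chi(\Sigma))+\sum\deg v_i$. The bigraded vector space $\cS(Z)$ is spanned by the fillings, subject to three relations:

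--- linearity in each label;

--- ambient isotopy;

--- {\sl enclosing}: if a $4$-ball $B$ has its boundary transverse to $\Sigma$, and each input is either interior to $B$ or disjoint from it, then the part of the filling in $B$ may be replaced by the single input $B$, with the label given by 1.4.

In particular an input may be shrunk to a smaller concentric ball, the surface being extended radially. So inputs behave like points in general position arguments.

If $Z$ is a $4$-sphere, we may enclose a filling in the complement of a small ball. The resulting number does not depend on this ball, because the complement of the filling is connected. This identifies $\cS(Z)$ with $\Q$.
\sk
\noi{\bf 2.2 Cutting a neck.} Let $L$ be a link in a $3$-sphere $Y$. Set $V=\Kh(Y,L)$ and $V'=\Kh(-Y,-L)$. Cap off $Y\times[0,1]$ with two inputs labelled $a\in V$ and $b\in V'$. Together with $L\times[0,1]$ they form a filling of a $4$-sphere, that is a number $\langle a,b\rangle$. This pairing has bidegree $0$.

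Suppose that a filling of $Z$ meets a ball $D^3\times[0,1]$ exactly in $L\times[0,1]$, with $L$ interior to $D^3$. Enclose this ball. Its boundary link is split, so by 1.4.3 its label is a tensor $\sum u'_i\otimes u_i\in V'\otimes V$, where we take $(u_i)$ to be a homogeneous basis of $V$. The filling is therefore equal to the sum over $i$ of the fillings in which the neck $L\times[0,1]$ is replaced by two inputs labelled $u'_i$ and $u_i$.

Applying this in a collar of an input labelled $a$, we get $a=\sum\langle a,u'_i\rangle u_i$. Since $V$ and $V'$ have the same dimension, the pairing is perfect and $(u'_i)$ is the dual basis of $(u_i)$.
\sk
\noi{\bf 2.3 Dots.} Suppose $L$ is an unknot. Let $D\in V$ be the class of a trivial disk, of bidegree $(0,1)$. Let $D^\bullet$ be the class of bidegree $(0,-1)$ whose pairing with the trivial disk is $1$. An input labelled $D$ may be replaced by a disk. An input labelled $D^\bullet$ will be called a {\sl dot}. We have the following rules.

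--- A dot can be moved along its component of the surface. On a cylinder over a knot $K$ it acts as an operator $x=\pm\alpha_p$ on $\Kh(K)$.

--- Two dots on the same component give $0$, because they can be enclosed in an input whose label has $q$-degree $-3$.

--- A tube is the sum of the two fillings obtained by compressing it and putting a dot on one side or on the other. Indeed the tensor of 2.2 is $D\otimes D^\bullet+D^\bullet\otimes D$.
\sk
Now let $Z$ be closed and connected, and let $Y$ be a $3$-sphere separating $Z$. Capping off the two sides we get closed manifolds $Z_1$ and $Z_2$, with $Y$ oriented as the boundary of the first side. Consider a filling $F$ whose inputs miss $Y$ and whose surface meets $Y$ transversally in a link $L$. Using the caps as new inputs, we get fillings $F_1(b)$ of $Z_1$ and $F_2(a)$ of $Z_2$, for $b\in V'$ and $a\in V$.
\sk
\noi{\bf 2.4 Proposition} (see [MN])\,{\bf:} {\sl The formula
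$$\Delta(F)=\sum_iF_1(u'_i)\otimes F_2(u_i)$$
defines an isomorphism $\Delta:\cS(Z)\to\cS(Z_1)\otimes\cS(Z_2)$ of bidegree $0$. Its inverse $\mu$ is given by disjoint union of fillings.}
\sk
\noi{\bf Proof:} Take a bicollar $Y\times[0,1]$. Call a level $Y\times\{\tau\}$ good if it misses the inputs and is transverse to the surface. Every good level gives a value for the formula.

Let $\tau<\tau'$ be two good levels. The part of $F$ between them induces a map $f:V_\tau\to V_{\tau'}$ and, read backwards, a map $f':V'_{\tau'}\to V'_\tau$. We have $\langle fa,b\rangle=\langle a,f'b\rangle$, as both sides evaluate the same filling of a $4$-sphere. By enclosing, $F_1^{\tau'}(b)=F_1^\tau(f'b)$ and $F_2^\tau(a)=F_2^{\tau'}(fa)$. So the two levels give the same value.

Consider an isotopy between two fillings having good levels. Shrinking the inputs does not change the values at the two ends. Once the inputs are small enough, Sard's theorem provides a good level at each time. This level stays good at nearby times. The two halves then change by isotopies which transport the labels by mutually contragredient isomorphisms, so the value is locally constant. Hence $\Delta$ is defined for all fillings and is invariant under isotopy. To check the enclosing relation we may move the enclosing ball off $Y$, and the relation then holds in $Z_1$ or in $Z_2$. So $\Delta$ is well defined.

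A filling, or a one-parameter family of fillings, generically misses a given point. Therefore removing a point or a closed ball from $Z_j$ does not change $\cS(Z_j)$, and disjoint union defines a map $\mu$. Clearly $\Delta\mu$ is the identity. Cutting the neck $L\times[0,1]$ as in 2.2 shows that $\mu\Delta$ is the identity.\cqfd
\vskip 24pt
\noi{\bf 3. The line in the projective plane.}
\sk
\noi{\bf 3.1 The links $L_r$.} Let $E$ be a line in $\CP^2$ and $P$ be a tubular neighborhood of $E$. The closure of the complement of $P$ is a ball $B$, and $\partial B\to E$ is the Hopf fibration. Two fibres with the same orientation have linking number $+1$ in $\partial B$.

For $r\geq0$, set $n=2r+1$. Denote by $L_r$ the union of $n$ fibres, of which $r+1$ are oriented positively and $r$ negatively. As an unoriented link it is the positive torus link $T(n,n)$. We use two known computations.

(T1) If all components of $T(n,n)$ are oriented in the same way, its Khovanov homology vanishes in homological degrees greater than $\lfloor n^2/2\rfloor$ ([St] for even $n$, [Tg] for odd $n$; see also [Re]).

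(T2) If $p$ components are oriented one way and $p'=n-p$ the other way, the Rasmussen invariant is $(|p-p'|-1)^2-2\min(p,p')$ [Re, Theorem 1.1].

Reversing $r$ components lowers the homological degree by $2r(r+1)=\lfloor n^2/2\rfloor$. So we have:
$$\Kh^{h,*}(L_r)=0\ \hbox{ for }h>0,\hskip 36pt s(L_r)=-2r$$
An orientation of $L_r$ is a family of signs $o=(\varepsilon_1,\dots,\varepsilon_n)$. By (L1), $\ss_o$ has homological degree $(1-(\sum\varepsilon_i)^2)/2$. This is $0$ exactly when $\sum\varepsilon_i=\pm1$. For such an $o$, the reoriented link is isotopic to $L_r$ or to its reverse, and it has the same filtered complex as $L_r$. So (L3) applies to $\ss_o$ with $s=-2r$. In particular $\Lee^0(L_r)\subset\cF_{-2r-1}$. Set:
$$G_r=\Lee^0(L_r)/(\Lee^0(L_r)\cap\cF_{-2r+1})$$
No differential of the spectral sequence leaves homological degree $0$. Hence each graded piece of $\Lee^0(L_r)$ is naturally a quotient of the corresponding $\Kh^{0,j}(L_r)$. In particular we have a surjection $\pi_r:\Kh^{0,-2r-1}(L_r)\to G_r$. We extend it by $0$ to the other bidegrees.

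Two oppositely oriented fibres of $L_{r+1}$ bound an annulus, namely the preimage of an arc in $E$ missing the other fibres. This annulus, together with cylinders on the other fibres, is a cobordism $A_r$ from $L_r$ to $L_{r+1}$. It is unique up to composition with isotopies at the two ends. Denote by $A_r^\bullet$ the same cobordism with a dot on the annulus.
\sk
\noi{\bf 3.2 Lemma:} {\sl There are linear forms $\lambda_r:\Kh(L_r)\to\Q$, invariant under the isotopies from $L_r$ to itself, such that:
$$\lambda_0(D^\bullet)=1\hskip 36pt\lambda_{r+1}\circ A_r=0\hskip 36pt\lambda_{r+1}\circ A_r^\bullet=\lambda_r$$}
\noi{\bf Proof:} We first show that $G_r$ has dimension $1$. By (L3), each generator $\ss_o$ of degree $0$ is nonzero in $G_r$, and $\ss_o$ and $\ss_{\overline o}$ are proportional in $G_r$. So it is enough to compare the orientations with $\sum\varepsilon_i=1$.

Let $o\neq o_0$ be one of them. It reverses a positive fibre $i$ and a negative fibre $j$ of $L_r$. Let $o'$ be obtained from $o$ by restoring these two fibres. Consider the cobordism $A_{r-1}$ whose annulus joins $i$ and $j$, and let $o''$ be the restriction of $o$ to the other fibres. By (L2):
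$$A_{r-1}(\ss_{o''})=a\,\ss_o+b\,\ss_{o'}\hskip 24pt a,b\neq0\eqno(1)$$
The class $\ss_{o''}$ lies in $\cF_{-2r+1}$, and $A_{r-1}$ preserves the filtration. So $a\,\ss_o+b\,\ss_{o'}=0$ in $G_r$. By induction on the number of reversed fibres, $G_r$ is spanned by $\ss_{o_0}$. Lemma 1.3 then shows that isotopies act trivially on $G_r$.

Let $p$ be a point of the fibre $i$, and let $r\geq1$. The map $\alpha_pA_{r-1}$ lowers the filtration by at most $2$, so it induces a map $G_{r-1}\to G_r$. By (1) and (L1) it sends $\ss_{o''}$ to $\pm(a\,\ss_o-b\,\ss_{o'})=\pm2a\,\ss_o$. So it is an isomorphism.

We can now choose inductively identifications $G_r\simeq\Q$ for which the forms $\lambda_r=\pi_r$ satisfy the first and third relations. Finally $\pi_{r+1}\circ A_r$ can only be nonzero on $\Kh^{0,-2r-3}(L_r)$. There it factors through the graded piece of $\Lee^0(L_r)$ in degree $-2r-3$, which is zero.\cqfd
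\sk
\noi{\bf 3.3 Proposition} (see [RW])\,{\bf:} {\sl The class $e\in\cS(\CP^2)$ of a line with one dot is not zero.}
\sk
\noi{\bf Proof:} We construct a linear form $\lambda$ on $\cS(\CP^2)$. Call a filling $F$ good if its inputs miss $E$ and its surface $\Sigma$ is transverse to $E$. Set $\lambda(F)=0$ unless $\Sigma\cdot E=1$. In that case $\Sigma$ meets $E$ in $r+1$ positive and $r$ negative points, for some $r$. After an isotopy fixing $E$, the inputs lie in $B$ and $\Sigma\cap P$ is a union of fibres. The part of $F$ in $B$ then gives a class $z(F)\in\Kh(L_r)$, well defined up to the action of isotopies. Set:
$$\lambda(F)=\lambda_r(z(F))$$

Consider an isotopy between two good fillings. Since $E$ has codimension $2$, we may shrink the inputs and arrange that they miss $E$ at all times. We may also suppose that the surface is transverse to $E$, except for finitely many finger moves and their inverses. Between these moves, $\lambda$ is constant by the invariance of $\lambda_r$.

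A finger move changes $F$ into a filling $F'$ which can be described as follows. Take the part of $P$ lying over a short arc of $E$. Its boundary is a $2$-sphere, made of two fibres and an annulus. Push the annulus slightly into $B$, and join it to $\Sigma$ by a tube. Compressing this tube as in 2.3, we get:
$$z(F')=A_r^\bullet(z(F))+A_r(z(F^\bullet))$$
where $F^\bullet$ is $F$ with a dot at the foot of the tube. Lemma 3.2 gives $\lambda(F')=\lambda(F)$.

So $\lambda$ is defined for all fillings and is invariant under isotopy. An enclosing ball can be moved off $P$, so $\lambda$ respects the enclosing relation too. For a dotted line different from $E$ we have $z=D^\bullet$. Hence $\lambda(e)=1$.\cqfd
\vskip 24pt
\noi{\bf 4. Sections by $3$-spheres.}
\sk
This section contains the proof of theorem C.
\sk
\noi{\bf 4.1 Notations.} Fix a round unknot $U\subset S^3$ and a ball $D^3$ meeting it in a diameter. We represent every knot $K$ so that it agrees with $U$ outside $D^3$ and near $\partial D^3$. In the definition of $(M_g,F_g(K))$, all connected sums are made with the pair $(S^1\times S^3,S^1\times K)$. The sum with $(\CP^2,\CP^1)$ is made at a point interior to $S^1\times D^3$ and close to its boundary. The other sums are made outside $S^1\times D^3$. In this way all the surfaces $F_g(K)$ lie in the same manifold $M_g$.

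In the $j$-th summand $S^1\times S^3$, choose a sphere $Y_j=\{*\}\times S^3$ and a circle $\gamma_j=S^1\times\{*\}$, both missing the balls used for the connected sums. We take $\gamma_j$ disjoint from the surface and from $S^1\times D^3$. The sphere $Y_1$ meets $F_g(K)$ in the knot $K$, and the other spheres $Y_j$ meet it in unknots.

Let $\widetilde M$ be the universal cover of $M_g$, and $\widetilde F$ be the preimage of $F_g(K)$. The lifts of the $Y_j$ cut $\widetilde M$ into compact blocks, indexed by the vertices of a tree.
\sk
\noi{\bf 4.2 A finite region of the cover.} Let $W$ be a connected union of finitely many blocks and $\Sigma=\widetilde F\cap W$. Let $Z$ be the closed manifold obtained by capping off the boundary spheres of $W$ with balls.

The lifts of the connected sum spheres exhibit $(W,\Sigma)$ as a connected sum of pairs of two kinds:

--- {\sl cylinders} $([0,1]\times S^3,[0,1]\times J)$, with $J=K$ or $J=U$;

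--- {\sl planes} $(\CP^2,\CP^1)$.

\noi The two ends of each cylinder are boundary spheres of $W$, and all boundary spheres arise in this way. Let $\Gamma$ be the graph with one vertex for each of these pairs and one edge for each connected sum. It is a tree, because $W$ is simply connected.

Choose a cylinder with $J=K$ and call it the root. By lemma 1.5 and the perfectness of the pairing, every other cylinder $v$ has homogeneous labels $a_v,b_v$ for its two ends such that $\langle xa_v,b_v\rangle=1$. Fix such labels. For $a\in\Kh(K)$ and $b\in\Kh(-S^3,-K)$, label the ends of the root by $a$ and $b$. With the caps as inputs, $\Sigma$ becomes a filling $\Sigma(a,b)$ of $Z$.
\sk
\noi{\bf 4.3 Lemma:} {\sl There are homogeneous classes $c,c'\in\cS(Z)$, with $c\neq0$ and $\deg c'=\deg c+(0,2)$, such that for all $a$ and $b$:
$$\Sigma(a,b)=\langle a,b\rangle\,c+\langle xa,b\rangle\,c'$$}
\noi{\bf Proof:} The manifold $Z$ is a connected sum of manifolds $Z_v$, where $Z_v$ is a $4$-sphere for a cylinder and $\CP^2$ for a plane. Each connected sum sphere meets $\Sigma$ in an unknot. Apply proposition 2.4 along all these spheres. This identifies $\cS(Z)$ with $\bigotimes_v\cS(Z_v)$.

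By 2.3, $\Sigma(a,b)$ becomes a sum with one term for each way of assigning to every edge of $\Gamma$ one of its two endpoints. In each term, the surface at a vertex carries one dot for each edge assigned to that vertex. A term vanishes if some vertex has two dots.

Consider a nonzero term in which the root has no dot. The tree $\Gamma$ has as many edges as it has vertices other than the root. So each of these vertices has exactly one dot. Working inwards from the leaves, we see that each edge must be assigned to its endpoint farther from the root. In this unique term the root contributes $\langle a,b\rangle$, every other cylinder contributes $\langle xa_v,b_v\rangle=1$, and every plane contributes $e$. So the term is $\langle a,b\rangle\,c$ with $c=e\otimes\dots\otimes e$. The class $c$ is not zero, by proposition 3.3.

In the remaining terms the root has one dot and contributes $\langle xa,b\rangle$. The other vertices carry one dot fewer than before, and their contribution does not depend on $a$ and $b$. The sum of these contributions is the class $c'$.\cqfd
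\sk
\noi{\bf 4.4 Proof of theorem C.} Set $L=Y\cap F_g(K)$. Since $Y$ is simply connected, it lifts to a sphere $\widetilde Y\subset\widetilde M$, and $(\widetilde Y,\widetilde Y\cap\widetilde F)$ is diffeomorphic to $(Y,L)$. The number $\gamma_1\cdot Y$ is the sum of the numbers $\ell\cdot\widetilde Y$, where $\ell$ runs over the lines covering $\gamma_1$. Choose a line $\ell$ with $\ell\cdot\widetilde Y\neq0$.

Take a region $W$ as in 4.2 containing $\widetilde Y$ in its interior. The intersection $\ell\cap W$ is an arc joining the two ends of a cylinder with $J=K$. Take this cylinder as the root.

The sphere $\widetilde Y$ separates the simply connected manifold $Z$. It also separates the two ends of the root, because its intersection number with the arc is not zero. Let $Z_1$ and $Z_2$ be the two sides, capped off, with the input labelled $a$ in $Z_1$. We need no information about these two manifolds. By proposition 2.4:
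$$\Delta(\Sigma(a,b))=\sum_i\Sigma_1(a,u'_i)\otimes\Sigma_2(u_i,b)\eqno(2)$$
Here $(u_i)$ is a basis of $\Kh(Y,L)$, and $\Sigma_1$ and $\Sigma_2$ are the two halves of the filling, with the fixed labels $a_v,b_v$ on the other inputs.

The class $\Delta(c)$ is homogeneous and not zero. By expanding it in homogeneous bases, we find homogeneous linear forms $\varphi_1$ on $\cS(Z_1)$ and $\varphi_2$ on $\cS(Z_2)$ such that $(\varphi_1\otimes\varphi_2)(\Delta c)=1$. For degree reasons $(\varphi_1\otimes\varphi_2)(\Delta c')=0$. Define a homogeneous linear map $f:\Kh(K)\to\Kh(Y,L)$ by:
$$f(a)=\sum_i\varphi_1(\Sigma_1(a,u'_i))\,u_i$$
Applying $\varphi_1\otimes\varphi_2$ to (2) and using lemma 4.3, we get for homogeneous $a$ and $b$:
$$\langle a,b\rangle=\pm\varphi_2\bigl(\Sigma_2(f(a),b)\bigr)$$
Since the pairing is perfect, $f$ is injective.\cqfd
\vskip 24pt
\noi{\bf 5. Topological isotopies.}
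\sk
We use two results of topological $4$-manifold theory.

(F1) Every homeomorphism between the boundaries of two compact contractible $4$-manifolds extends to a homeomorphism of the manifolds ([Fr], [FQ, section 11.1]).

(F2) Let $N$ be a compact simply connected $4$-manifold with boundary $S^3$. A homeomorphism of $N$ which is the identity on $\partial N$ and on $H_2(N;\Z)$ is isotopic to the identity relative to $\partial N$ ([OP], extending the theorem of Perron and Quinn).
\sk
\noi{\bf 5.1 Lemma:} {\sl Let $D_0$ and $D_1$ be smooth disks in $B^4$ bounded by the same oriented knot. Then the disks $D'_i=D_i\#\CP^1$ in $N=B^4\#\CP^2$ are related by an ambient topological isotopy fixing $\partial N$.}
\sk
\noi{\bf Proof:} The two disks represent the same generator of $H_2(N,\partial N)$, so they induce the same framing on their boundary. Let $N_i$ be the union of a collar of $\partial N$ and a tubular neighborhood of $D'_i$. There is a diffeomorphism $h:N_0\to N_1$ which is the identity on $\partial N$ and sends $D'_0$ to $D'_1$.

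Let $C_i$ be the closure of $N\setminus N_i$. Its fundamental group is normally generated by a meridian of $D'_i$. This meridian is null-homotopic, because a second line of $\CP^2$ meets $D'_i$ transversally in a single point. Moreover $H_2(N_i)\to H_2(N)$ is an isomorphism, so $C_i$ is acyclic by duality. Thus $C_0$ and $C_1$ are contractible.

By (F1), $h$ extends to a homeomorphism of $N$. It acts trivially on $H_2(N)\simeq H_2(N,\partial N)$, since it sends $D'_0$ to $D'_1$. The result follows from (F2).\cqfd
\sk
\noi{\bf 5.2 Proposition:} {\sl If $K$ is slice, an ambient topological isotopy of $M_g$, supported in $(S^1\times D^3)\#\CP^2$, sends $F_g(K)$ to $F_g(U)$.}
\sk
\noi{\bf Proof:} Set $k=K\cap D^3$ and $u=U\cap D^3$. Since $K$ is slice, there is a smooth concordance $C$ from the arc $k$ to the arc $u$ in $[0,1]\times D^3$ which is a product near the boundary. Let $\theta_0\in S^1$ be the coordinate of the point where $\CP^2$ is attached. We take the attaching ball small enough to lie in the region where all our arcs agree with $u$.

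Choose an interval $I\subset S^1$ containing $\theta_0$ in its interior. The ball $I\times D^3$ contains two disks with the same boundary: the product $I\times k$, and the concordance $C$ followed by its reflection. We arrange that the second disk is the product with $u$ near a level $\theta_1\in I$ away from the attaching ball. Lemma 5.1, applied in $(I\times D^3)\#\CP^2$, gives a topological isotopy from $F_g(K)$ to a smooth surface $F'$ whose section at the level $\theta_1$ is $u$.

Now let $I'$ be the complement in $S^1$ of a small open interval around $\theta_1$. In $(I'\times D^3)\#\CP^2$, the surface $F'$ is the sum of a line and a disk which has the same boundary as $I'\times u$. A second application of lemma 5.1 sends $F'$ to $F_g(U)$.\cqfd
\vskip 24pt
\noi{\bf 6. Exotic closed surfaces.}
\sk
\noi{\bf 6.1 Proof of theorem A.} The first assertion is proposition 5.2.

Suppose that a diffeomorphism $\phi$ of $M_g$ sends $F_g(K)$ to $F_g(K')$. The spheres $\phi^{-1}(Y_j)$ represent a basis of $H_3(M_g;\Q)$, and $\gamma_1$ is not zero in $H_1(M_g;\Q)$. So one of these spheres has a nonzero intersection number with $\gamma_1$. It meets $F_g(K)$ transversally in a knot which is, up to orientations, $K'$ or $U$. The dimension of $\Kh$ is at least $2$ for every knot, and it is unchanged by mirroring. So theorem C gives:
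$$\dim\Kh(K)\leq\max(\dim\Kh(K'),2)=\dim\Kh(K')$$
The opposite inequality follows by considering $\phi^{-1}$.

Suppose now that the exteriors of the two surfaces are diffeomorphic. Their boundaries are circle bundles of Euler number $\pm1$ over a surface of genus $g\geq1$. A diffeomorphism between two such manifolds is isotopic to a fibre preserving one [Wa], and therefore to a bundle map with structure group $O(2)$. This map extends over the disk bundles and preserves the zero sections. So we are reduced to the previous case.

Finally let $K_m$ be the connected sum of $m$ right-handed and $m$ left-handed trefoils. It is slice and alternating, with determinant $9^m$. By [Le] we have $\dim\Kh(K_m)=9^m+1$. The surfaces $F_g(K_m)$ form the desired infinite family.\cqfd
\sk
\noi{\bf 6.2 Proof of theorem B.} Perform surgery on the circles $\gamma_1,\dots,\gamma_g$. Each summand $S^1\times S^3$ becomes a $4$-sphere in which the belt sphere is unknotted. So $M_g$ becomes $\CP^2$, and the belt spheres form a trivial link. The surface $F_g(K)$ becomes a surface of genus $g$ homologous to a line. Denote by $\Lambda(K)$ the union of this surface and the belt spheres.

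The isotopy of proposition 5.2 is supported away from the circles $\gamma_j$. So the links $\Lambda(K_m)$ are all topologically isotopic.

Consider a diffeomorphism of $\CP^2$ sending $\Lambda(K_m)$ to $\Lambda(K_{m'})$. As $g\geq1$, it permutes the spheres and matches the two surfaces of genus $g$. We may suppose that it is a bundle map on tubular neighborhoods $S^2\times D^2$ of the spheres. Every map from $S^2$ to $O(2)$ is null-homotopic, so we may even suppose that it is a product there. It then extends over the reverse surgeries and gives a diffeomorphism of $M_g$ sending $F_g(K_m)$ to $F_g(K_{m'})$. Theorem A implies $m=m'$.\cqfd
\sk
\noi{\bf 6.3 Remark:} For $g=1$, theorem C gives injections in both directions. So the diffeomorphism type of $(M_1,F_1(K))$ determines the bigraded space $\Kh(K)$, up to an overall shift and up to replacing $K$ by its mirror image. Also, the proofs are unchanged if more summands $(\CP^2,\CP^1)$ are added. Thus theorem A holds for the resulting surfaces of self-intersection $n$ in $n\CP^2\#g(S^1\times S^3)$, for all $n\geq1$.
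\sk
\noi{\bf 6.4 Remark:} Ren and Zhan [RZ] have shown that Khovanov cobordism maps are insensitive to rim surgery. This does not conflict with theorem A. Our rim surgery is made along a curve of infinite order in $\pi_1(M_g)$. In the universal cover it becomes a modification along infinite lines, which changes the boundary links of the regions $W$.
\sk
\noi{\bf 6.5 Question:} Without the summand $\CP^2$, theorem C still holds with the same proof, but the surfaces are then already knotted topologically. Can sections by $3$-spheres detect exotic closed oriented surfaces in a connected sum of copies of $S^1\times S^3$? By the surgery of 6.2, this would give exotic surface links in $S^4$.
\vskip 24pt
\noi{\bf References: }

\begin{list}{}{\leftmargin 52pt \labelsep 10pt \labelwidth 42pt \itemsep 0pt}
\item[{[BN]}] Dror Bar-Natan -- {\sl Khovanov's homology for tangles and cobordisms}, Geom. Topol. {\bf 9} (2005), 1443--1499.
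\item[{[BW]}] Anna Beliakova, Stephan Wehrli -- {\sl Categorification of the colored Jones polynomial and Rasmussen invariant of links}, Canad. J. Math. {\bf 60} (2008), 1240--1266.
\item[{[Fi]}] Sergey Finashin -- {\sl Knotting of algebraic curves in $\CP^2$}, Topology {\bf 41} (2002), 47--55.
\item[{[FKV]}] Sergey Finashin, Matthias Kreck, Oleg Viro -- {\sl Exotic knottings of surfaces in the $4$-sphere}, Bull. Amer. Math. Soc. {\bf 17} (1987), 287--290.
\item[{[FQ]}] Michael Freedman, Frank Quinn -- {\sl Topology of $4$-manifolds}, Princeton Math. Series 39 (1990).
\item[{[Fr]}] Michael Freedman -- {\sl The topology of four-dimensional manifolds}, J. Diff. Geom. {\bf 17} (1982), 357--453.
\item[{[FS]}] Ronald Fintushel, Ronald Stern -- {\sl Surfaces in $4$-manifolds}, Math. Res. Lett. {\bf 4} (1997), 907--914.
\item[{[HS]}] Kyle Hayden, Isaac Sundberg -- {\sl Khovanov homology and exotic surfaces in the $4$-ball}, J. Reine Angew. Math. {\bf 809} (2024), 217--246.
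\item[{[Ja]}] Magnus Jacobsson -- {\sl An invariant of link cobordisms from Khovanov homology}, Alg. Geom. Topol. {\bf 4} (2004), 1211--1251.
\item[{[Kh]}] Mikhail Khovanov -- {\sl A categorification of the Jones polynomial}, Duke Math. J. {\bf 101} (2000), 359--426.
\item[{[Ki]}] Hee Jung Kim -- {\sl Modifying surfaces in $4$-manifolds by twist spinning}, Geom. Topol. {\bf 10} (2006), 27--56.
\item[{[KM]}] Peter Kronheimer, Tomasz Mrowka -- {\sl Khovanov homology is an unknot-detector}, Publ. Math. IHES {\bf 113} (2011), 97--208.
\item[{[Le]}] Eun Soo Lee -- {\sl An endomorphism of the Khovanov invariant}, Adv. Math. {\bf 197} (2005), 554--586.
\item[{[LS]}] Robert Lipshitz, Sucharit Sarkar -- {\sl A mixed invariant of nonorientable surfaces in equivariant Khovanov homology}, Trans. Amer. Math. Soc. {\bf 375} (2022), 8807--8849.
\item[{[LZ]}] Adam Levine, Ian Zemke -- {\sl Khovanov homology and ribbon concordances}, Bull. London Math. Soc. {\bf 51} (2019), 1099--1103.
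\item[{[MN]}] Ciprian Manolescu, Ikshu Neithalath -- {\sl Skein lasagna modules for $2$-handlebodies}, J. Reine Angew. Math. {\bf 788} (2022), 37--76.
\item[{[MWW]}] Scott Morrison, Kevin Walker, Paul Wedrich -- {\sl Invariants of $4$-manifolds from Khovanov--Rozansky link homology}, Geom. Topol. {\bf 26} (2022), 3367--3420.
\item[{[OP]}] Patrick Orson, Mark Powell -- {\sl Mapping class groups of simply connected $4$-manifolds with boundary}, arXiv:2207.05986.
\item[{[Ra1]}] Jacob Rasmussen -- {\sl Khovanov homology and the slice genus}, Invent. Math. {\bf 182} (2010), 419--447.
\item[{[Ra2]}] Jacob Rasmussen -- {\sl Khovanov's invariant for closed surfaces}, math.GT/0502527.
\item[{[Re]}] Qiuyu Ren -- {\sl Lee filtration structure of torus links}, arXiv:2305.16089.
\item[{[RW]}] Qiuyu Ren, Michael Willis -- {\sl Khovanov homology and exotic $4$-manifolds}, arXiv:2402.10452.
\item[{[RZ]}] Qiuyu Ren, Fang-Rong Zhan -- {\sl Insensitivity of Khovanov homology under rim surgery}, arXiv:2607.25302.
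\item[{[St]}] Marko Sto\v si\'c -- {\sl Khovanov homology of torus links}, Topology Appl. {\bf 156} (2009), 533--541.
\item[{[Ta]}] Kokoro Tanaka -- {\sl Khovanov--Jacobsson numbers and invariants of surface-knots derived from Bar-Natan's theory}, Proc. Amer. Math. Soc. {\bf 134} (2006), 3685--3689.
\item[{[Te]}] Yikai Teng -- {\sl End Khovanov homology and exotic Lagrangian planes}, preprint (2025).
\item[{[Tg]}] Keiji Tagami -- {\sl The maximal degree of the Khovanov homology of a cable link}, Alg. Geom. Topol. {\bf 13} (2013), 2845--2896.
\item[{[Vo]}] Pierre Vogel -- {\sl Functoriality of Khovanov homology}, J. Knot Theory Ramifications {\bf 29} (2020), arXiv:1505.04545.
\item[{[Wa]}] Friedhelm Waldhausen -- {\sl Eine Klasse von $3$-dimensionalen Mannigfaltigkeiten I, II}, Invent. Math. {\bf 3} (1967), 308--333, and {\bf 4} (1967), 87--117.
\item[{[We]}] Paul Wedrich -- {\sl From link homology to topological quantum field theories}, arXiv:2509.08478.
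\end{list}
\end{document}
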